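\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\sect}[1]{\refstepcounter{section}\begin{center}{\bf \S\thesection. #1}\end{center}}
\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\Lim}{\mathop{\rm Lim}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ba}{\mathbf a}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\bf\large A positive proportion of the zeros of the Epstein zeta-function are simple and lie on the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\small For every integral positive definite binary quadratic form, a positive proportion of the zeros of its Epstein zeta-function are shown to be simple and on the critical line. The proportion exceeds an absolute constant. The same holds for real linear combinations of any number of Hecke $L$-functions, and for almost all forms with real coefficients.}
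\end{center}

\sect{Introduction}

Selberg \cite{S42} showed that a positive proportion of the zeros of $\zeta(s)$ lie on the line $\Real s=1/2$. His method counts changes of sign, so it finds zeros of odd order. Heath-Brown \cite{HB} and Selberg deduced from Levinson's method that a positive proportion of the zeros are both simple and critical. This proportion is now known to exceed two thirds \cite{AF}.

Less is known in degree two. Hafner \cite{Haf} carried Selberg's theorem over to cusp forms. Simple zeros were found by Conrey, Ghosh and Gonek \cite{CGG} for the zeta-function of a quadratic field, and by Booker \cite{Bo} and de Faveri \cite{dF} for holomorphic newforms. The unconditional bounds in these three papers fall short of a positive proportion by a power of the height.

A linear combination of $L$-functions with a common functional equation may have many zeros off the critical line \cite{DH}. Almost all of its zeros are nevertheless expected to be simple and critical. Bombieri and Hejhal \cite{BH} proved this under the Riemann hypothesis and a spacing hypothesis for the summands, using the fact that one summand dominates on most short intervals. Unconditionally, Selberg obtained a positive proportion of critical zeros for combinations of Dirichlet $L$-functions, and Lamzouri \cite{La} has obtained $31\%$ for two summands. Rezvyakova \cite{R16,R24} treated combinations of $P$ Hecke $L$-functions of an imaginary quadratic field, and with them the Epstein zeta-functions of fundamental discriminant. Her proof gives $\gg P^{-3}T\log T$ critical zeros of odd order with ordinates in $[T,2T]$.

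We improve the main theorem of \cite{R24} in three respects. The zeros that we find are simple. Their proportion does not depend on the number of summands or on the field. Finally, the form may have any discriminant, and almost all real forms are covered as well.

The proof does not count changes of sign. A real function $y$ of compact support with no simple zero satisfies $\|y'\|_2^2\le\frac35\|y\|_2\|y''\|_2$, whereas for arbitrary $y$ the best constant is $1$. We show that Hardy functions of degree two violate a local form of this inequality on a positive proportion of short intervals. The integration by parts behind the inequality is familiar from the study of roots of non-negative functions \cite{LV}. The idea of confronting an integral inequality with moments of Hardy's function is due to Hall \cite{Hall}, who used it for gaps between zeros. In passing to linear combinations we follow Bombieri, Hejhal and Selberg, except that all means are computed on the set where a given summand dominates.

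The results are stated in \S2 and the method is set out in \S3. The mean value theorem on which it rests is stated in \S4 and proved in \S\S5--7. Real forms are treated in \S8.

\sect{Definitions and statement of the main results}

For a positive definite binary quadratic form $Q$ put
$$\zeta_Q(s)=\sum_{v\in\mathbb Z^2\setminus\{0\}}Q(v)^{-s}.$$
Let $N_s(F,T)$ be the number of simple zeros $\frac12+it$ of a function $F$ with $T\le t\le2T$. For each function in Theorems \ref{t1} and \ref{t3}, the number of all zeros with ordinates in $[T,2T]$ is of order $T\log T$. In the three theorems of this section $c$ is a positive {\it absolute} constant.

\begin{theorem}\label{t1}
Let $F$ be either a non-zero real linear combination of Hecke $L$-functions of ideal class characters of an imaginary quadratic field, or the Epstein zeta-function of an integral positive definite binary form. Then
$$N_s(F,T)\ge cT\log T\qquad(T\ge T_0(F)).$$
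\end{theorem}

We shall prove a more general statement. Call $L_\pi(s)=\sum\lambda_\pi(n)n^{-s}$ {\it primitive} in the following two cases.
\begin{itemize}
\item It is the $L$-function of a primitive Dirichlet character, $\zeta(s)$ included. Its degree is $d_\pi=1$.
\item It is the $L$-function, with centre $1/2$, of a cuspidal newform of any level and character, either holomorphic of integral weight or a Maass form of weight zero. Its degree is $d_\pi=2$.
\end{itemize}
Call $L$ {\it admissible} if it is primitive of degree two (the {\it cuspidal case}) or a product of two different primitive functions of degree one (the {\it split case}). Each function $L$ of degree $d$ among these, and also $L=\zeta_Q$ with $d=2$, has a real Hardy function
$$Z(t)=e^{i\theta(t)}L(\tfrac12+it),\qquad \theta'(t)=\tfrac d2\log t+O(1),\quad\theta^{(k)}(t)\ll t^{1-k}\quad(k\ge2).$$

\begin{theorem}\label{t2}
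Let $L_1,\dots,L_P$ be distinct admissible functions with Hardy functions $Z_1,\dots,Z_P$. Let $c_1(t),\dots,c_P(t)$ be non-zero real trigonometric polynomials with arbitrary real frequencies. Then, for all sufficiently large $T$, the function $\mathcal Z=\sum_jc_jZ_j$ has at least $cT\log T$ simple zeros in $[T,2T]$.
\end{theorem}

The example $\zeta(s)^2$ shows that the two factors in the split case must be different.

Theorem \ref{t2} implies Theorem \ref{t1}. The $L$-function of a complex class character belongs to a newform of weight one. That of a real class character is $L(s,\chi)L(s,\chi')$ with $\chi\chi'$ odd. These functions are therefore admissible, and they have the same $\theta$. If $Q$ is integral, its theta series is a modular form of weight one. Decomposing it into translates of newforms and of Eisenstein series \cite[\S\S4.6--4.9]{Mi}, we get $\zeta_Q=\sum_jD_jL_j$, where the $D_j$ are Dirichlet polynomials and the $L_j$ are admissible with gamma factor $\Gamma(s)$. The phases of $\zeta_Q$ and $L_j$ differ by linear functions of $t$. On taking real parts, we see that the Hardy function of $\zeta_Q$ has the form required in Theorem \ref{t2}.

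\begin{theorem}\label{t3}
Let $Q$ be a positive definite binary form with real coefficients.

{\rm(a)} For almost all $Q$, and for $Q=m^2+\alpha n^2$ with $\alpha>0$ algebraic of degree at least three, we have $N_s(\zeta_Q,T)\ge cT\log T$ for $T\ge T_0(Q)$.

{\rm(b)} For every $Q$ we have $N_s(\zeta_Q,T)\ge T^{5/6}$ for arbitrarily large $T$. If the coefficients are algebraic, this holds for all large $T$.
\end{theorem}

We have not computed $c$. It is very small, so the conjectured proportion one remains far away. We have also been unable to prove part (a) for every real form. The main obstacle is the fourth moment bound (\ref{fourth}).

We use two standard facts about primitive functions. The local parameters at $p$ have modulus at most $p^{7/64}$ \cite{Kim}. By Rankin--Selberg theory \cite[Ch.~5]{IK},
\begin{equation}\label{RS}
\sum_p\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}\,p^{-1-z}=\mathbf 1_{\pi=\pi'}\log\frac1z+h_{\pi,\pi'}(z)\qquad(\Real z>0),
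\end{equation}
with $h_{\pi,\pi'}$ holomorphic near $0$. Differentiation at $z=1/\log x$ gives
\begin{equation}\label{Mert}
\sum_{p\le x}|\lambda_\pi(p)|^2\frac{\log p}p\ll\log x .
\end{equation}

\sect{Detecting simple zeros of linear combinations}

We write $\widehat y(\xi)=(2\pi)^{-1/2}\int y(x)e^{-i\xi x}dx$. For $0<a\le1$ put
$$q(\xi)=(\xi^2-a^2)(\xi^2-9a^2).$$

\begin{lemma}\label{l1}
Let $y$ be real, smooth and of compact support, and suppose that $y'$ vanishes at every zero of $y$. Then $\int q(\xi)|\widehat y(\xi)|^2d\xi\ge0$.
\end{lemma}

\begin{proof}
On each component of the set $\{y\ne0\}$ we have
\begin{equation}\label{id}
(y''+3a^2y)^2-4a^2y'^2=\Big(y''+3a^2y-\frac{2y'^2}{3y}\Big)^2+\frac49\Big(\frac{y'^3}y\Big)'.
\end{equation}
By hypothesis, the derivative of $|y|$ is Lipschitz with constant $m=\max|y''|$. Since $|y|\ge0$, Taylor's formula gives Glaeser's inequality $y'^2\le2m|y|$. Hence $y'^3/y\to0$ at the ends of each component, and the integral of the left side of (\ref{id}) over the component is non-negative. Where $y=0$, the left side equals $y''^2\ge0$. It remains to apply Plancherel's formula, since $(\xi^2-3a^2)^2-4a^2\xi^2=q(\xi)$.
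\end{proof}

Put $\cL=\log T$ and $\ell=\log\log T$. Fix a smooth even $\varphi\ge0$ supported in $[-1,1]$ with $\int\varphi^2=1$. For $A\ge1$ let $\varphi_A(x)=A^{-1/2}\varphi(x/A)$. Given a smooth function $G$, let $G^*(t,\xi)$ be the Fourier transform of $x\mapsto\varphi_A(x)G(t+x/\cL)$. With $q_\pm=\max(\pm q,0)$, define three seminorms depending on $t$:
$$N_\pm(G)^2=\int q_\pm(\xi)|G^*(t,\xi)|^2d\xi,\qquad N(G)^2=\int(1+\xi^4)|G^*(t,\xi)|^2d\xi .$$
Then $N_\pm\le5N$. For real $G$, Lemma \ref{l1} shows that
\begin{equation}\label{crit}
N_-(G)>N_+(G)\quad\Longrightarrow\quad G\text{ has a simple zero within }A/\cL\text{ of }t.
\end{equation}

We shall see that the mean square of the Hardy function of an admissible $L$ is spread over the frequencies $\xi\cL$, $|\xi|\le1$, with density
$$\rho(\xi)=1\ \text{ in the cuspidal case},\qquad\rho(\xi)=1-|\xi|\ \text{ in the split case}.$$
We put $\rho=0$ outside $[-1,1]$. Let $a_0=1/2$ in the cuspidal case and $a_0=1/3$ in the split case. At $a=a_0$ the integral $\int q\rho$ equals, respectively,
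$$2\Big(\frac15-\frac56+\frac9{16}\Big)=-\frac{17}{120}\qquad\text{and}\qquad\frac1{15}-\frac5{27}+\frac19=-\frac1{135}.$$
In each case we may therefore fix $a\in(a_0,3/5)$ such that
\begin{equation}\label{gap}
\alpha_-:=\int q_-\rho\ >\ \alpha_+:=\int q_+\rho .
\end{equation}

Now consider $\mathcal Z$. Fix a smooth probability density $\omega$ with support in $(1,2)$, and write $\av G=T^{-1}\int G(t)\omega(t/T)\,dt$. The {\it measure} of a set of $t$ always refers to this average. Let $\lambda_j(n)$ be the coefficients of $L_j$, and put
$$Y=T^{1/\ell^2},\qquad\cP_j(t)=\sum_{p\le Y}\lambda_j(p)p^{-1/2-it},\qquad\mathbf P(t)=\ell^{-1/2}\big(\Real\cP_j(t)\big)_{j\le P}.$$
We show in \S\S6--7 that $\mathbf P$ converges in law to a centred Gaussian vector $\mathbf g$ whose coordinates are almost surely distinct. Let $S_j$ be the set of $t$ for which the $j$th coordinate of $\mathbf P(t)$ exceeds all the others. Its measure tends to a limit $p_j$, and $\sum p_j=1$. If $p_j>0$, we denote by $\av{\cdot}_j$ the average $\av\cdot$ conditioned on $S_j$.

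A mollifier $M_j(t)$ for $L_j$ is defined below. Suppose that, for suitable absolute constants $A$ and $c_0>0$, the following two estimates hold. First, if $p_j>0$ and $T$ is large, then
\begin{equation}\label{E1}
|M_j|\big(N_-(Z_j)-N_+(Z_j)\big)\ge c_0\quad\text{on a set of $\av\cdot_j$-measure at least }c_0.
\end{equation}
Secondly, outside a set of measure $o(1)$, for all $j$,
\begin{equation}\label{E2}
|M_j(t)|\le\ell^Ce^{-\Real\cP_j(t)},\qquad\max_{|x|\le A,\ k\le2}\big|\partial_x^kZ_j(t+x/\cL)\big|\le\ell^Ce^{\Real\cP_j(t)}.
\end{equation}

Theorem \ref{t2} then follows. Remove from $S_j$ a set of measure $o(1)$, so that (\ref{E2}) holds, $\Real(\cP_j-\cP_l)\ge\ell^{1/4}$ for $l\ne j$, and $|c_j(t)|\ge1/\ell$. The last condition can be met by the Kronecker--Weyl theorem, because $c_j$ comes from a non-zero real-analytic function on a torus. For each remaining $t$ write $\mathcal Z(\cdot)/c_j(t)=Z_j+R$. Then
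$$|M_j|N(R)\ll\ell^{2C+1}\big(\cL^{-1}+\exp(-\ell^{1/4})\big)=o(1).$$
So at those $t$ which also satisfy the inequality in (\ref{E1}), the criterion (\ref{crit}) applies to $\mathcal Z$. Summing over $j$, we find that the points within $A/\cL$ of a simple zero of $\mathcal Z$ have measure at least $c_0\sum p_j-o(1)=c_0-o(1)$. One zero accounts for measure $O(A/(T\cL))$, and this proves the theorem. It remains to establish (\ref{E1}) and (\ref{E2}).

\medskip
{\bf Notation.}
\begin{itemize}
\item The parameters are chosen in the order $a,A,\delta,\varepsilon$, and all four are absolute. Then $T\to\infty$. We write $\Lim=\lim_{\varepsilon\to0}\lim_{T\to\infty}$. The letter $C$ denotes constants which may depend on the $L_j$.

\item $V$ is a fixed real smooth function supported in $(-1,1)$ with $\int_0^\infty V'^2=1$. If $L_\pi(s)^{-1}=\sum\mu_\pi(n)n^{-s}$, then
$$M_\pi(t)=\sqrt\varepsilon\sum_n\frac{\mu_\pi(n)}{n^{1/2+it}}V\Big(\frac{\log n}{\varepsilon\cL}\Big).$$
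$M_j$ is the product of the $M_\pi$ over the primitive factors of $L_j$.

\item $Z_\pi$ and $\cP_\pi$ are the Hardy function and the prime sum of $L_\pi$. Following \cite{RS}, we use the truncated exponentials $E_\pi^\pm=\sum_{k\le\ell^{3/2}}(\pm\cP_\pi)^k/k!$. They have length $T^{o(1)}$.

\item $\Psi$ and $\Phi$ are smooth functions of compact support. For $G$ of polynomial growth,
$$G_\Psi(t)=\int G(t+x/\cL)k_\Psi(x)\,dx,\qquad k_\Psi(x)=\frac1{2\pi}\int\Psi(\xi)e^{-i\xi x}d\xi .$$
This operation multiplies $e^{i\xi\cL t}$ by $\Psi(\xi)$, and we measure spectra in the variable $\xi$. Replacing $\Psi(\xi)$ by $\Psi(\xi)e^{ix\xi}$ shifts $t$ by $x/\cL$. For real $G$, replacing $\Psi(\xi)$ by $\overline{\Psi(-\xi)}$ conjugates $G_\Psi$.

\item $\kappa_0$ is smooth and even, takes values in $[0,1]$, equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. We put $\Psi_0(\xi)=\kappa_0(\xi/2)$, $\kappa(\xi)=\kappa_0(\xi/\delta)$ and $\Omega=\Psi_0-\kappa$, where $0<\delta<1/200$.
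\end{itemize}

\sect{The main assertion}

\begin{lemma}\label{l2}
Let $L(s)=\sum\lambda(n)n^{-s}$ be primitive or admissible, of degree $d$. For $T/2\le t\le3T$,
\begin{equation}\label{band}
Z_\Psi(t)=e^{i\theta(t)}\sum_n\frac{\lambda(n)}{n^{1/2+it}}\Psi\Big(\frac{\theta'(t)-\log n}\cL\Big)+O(T^{d/4-1+o(1)}).
\end{equation}
Moreover, $Z-Z_{\Psi_0}$ and its first two derivatives are $O(T^{d/4-1+o(1)})$. The same holds for $\zeta_Q$, with $n$ running over the values of $Q$.
\end{lemma}

\begin{proof}
In the integral defining $Z_\Psi$, replace $\theta(t+x/\cL)$ by $\theta(t)+x\theta'(t)/\cL$. By the convexity bound and the rapid decay of $k_\Psi$, this causes an error of the stated size. Move the line of integration to $\mathop{\rm Im}x=-2\cL$. A pole of $L$ lies at $|x|\asymp T\cL$, where $k_\Psi$ is negligible. Termwise integration now gives (\ref{band}). For $\Psi$ with given support, the implied constant is bounded by a multiple of some $C^r$-norm of $\Psi$.

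Take $\Psi=1$ on $[-10,10]$. The sum in (\ref{band}) is then the Dirichlet series smoothly truncated beyond $T^{10}$. By Mellin inversion and a shift to $\Real s=-1/2$, it equals $L(\frac12+it)+O(T^{-1})$. The function $\Psi-\Psi_0$ has one part supported in $\xi\ge2$, for which the sum in (\ref{band}) is empty. Its other part is supported in $\xi\le-2$ and is handled by conjugation. This proves the bound for $Z-Z_{\Psi_0}$. Every derivative of this difference is $O(T)$, so the Landau--Kolmogorov inequality bounds the first two as claimed.
\end{proof}

Fix $j$ with $p_j>0$, and write $L,Z,M$ for $L_j,Z_j,M_j$. In the split case write $Z=Z^{(1)}Z^{(2)}$, where $Z^{(1)}$ and $Z^{(2)}$ are Hardy functions of the two factors.

\begin{theorem}\label{t4}
{\rm(a)} If $0$ is not in the support of $\Psi$, then
$$\Lim\av{|MZ_\Psi|^2}_j=\int|\Psi|^2\rho .$$
In the cuspidal case this also holds for $\Psi$ supported in $|\xi|<1/100$.

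{\rm(b)} In the split case, let $\Psi_1,\Phi_1$ be supported in one half-line $\pm\xi>u_1$, and $\Psi_2,\Phi_2$ in one half-line $\pm\xi>u_2$. The two signs are independent, $|u_i|<1/2$, and $u_1+u_2>0$. Then
$$\Lim\Big\langle|M|^2Z^{(1)}_{\Psi_1}Z^{(2)}_{\Psi_2}\overline{Z^{(1)}_{\Phi_1}Z^{(2)}_{\Phi_2}}\Big\rangle_j=\int_{-1/2}^{1/2}\Psi_1\overline{\Phi_1}\int_{-1/2}^{1/2}\Psi_2\overline{\Phi_2}.$$

{\rm(c)} Let $L_\pi$ be a primitive factor of $L$, let $k\in\{2,3\}$, and let $\Psi$ be supported in a half-line $\pm\xi>d_\pi/2-1/k$. Then $\av{|M_\pi Z_{\pi,\Psi}|^{2k}}_j$ has a finite limit as $T\to\infty$.

{\rm(d)} For any primitive $L_\pi$, and $\Psi$ supported in a half-line $\pm\xi>-1/100$,
$$\av{|E^-_\pi Z_{\pi,\Psi}|^2}\ll\ell^C,\qquad\av{|E^+_\pi M_\pi|^2}\ll\ell^C .$$

Here the supports lie in fixed compact sets of the kind described, and $\varepsilon$ is small in terms of these sets. In {\rm(a)--(c)} the limit in $T$ depends only on $\varepsilon$, $k$, the test functions and the case. All the means (divided by $\ell^C$ in {\rm(d)}) are bounded, uniformly in large $T$, by a multiple of the product of the $C^r$-norms of the test functions, for some $r$. The limits in $T$ obey such a bound independently of the $L_j$, and in {\rm(a)} and {\rm(b)} also uniformly in $\varepsilon$.
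\end{theorem}

The last two sentences allow us to shift the arguments by $x/\cL$, integrate against rapidly decreasing functions of $x$, and pass to the limit under the integral. We do so without further comment.

\medskip
{\it Derivation of} (\ref{E2}). Outside a set of measure $o(1)$ we have $|\cP_\pi|\le\ell$, because $\av{|\cP_\pi|^2}\ll\ell$. There $E_\pi^\pm=(1+o(1))e^{\pm\cP_\pi}$. Split $\Psi_0$ into two functions allowed in (d), and apply (d) to their products with $(i\xi)^ke^{ix\xi}$ for $k\le3$ and $|x|\le A$. Lemma \ref{l2} and the inequalities of Sobolev and Chebyshev give (\ref{E2}) for each primitive factor. We multiply these bounds.

\medskip
{\it Derivation of} (\ref{E1}). Choose an even $\Psi$ with values in $[0,1]$, supported in $a_0<|\xi|<2$ and equal to $1$ for $a\le|\xi|\le3a$. In the cuspidal case put $B=Z_\Psi$. In the split case put
$$H_0=Z^{(1)}_\Omega Z^{(2)}_\Omega,\qquad H_1=Z^{(1)}_\kappa Z^{(2)}_\Omega+Z^{(1)}_\Omega Z^{(2)}_\kappa,\qquad H_2=Z^{(1)}_\kappa Z^{(2)}_\kappa,$$
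and $B=(H_0)_\Psi$. By Lemma \ref{l2} and the convexity bound, $Z=H_0+H_1+H_2+O(T^{-1/3})$. In both cases define
$$b=|M|N_-(B),\qquad e=|M|\big(N_+(Z_\Omega)+N_-(Z_\Omega-B)+10N(Z_\kappa)\big).$$
Since $Z_{\Psi_0}=Z_\Omega+Z_\kappa$, Lemma \ref{l2} and the triangle inequality give
\begin{equation}\label{be}
|M|\big(N_-(Z)-N_+(Z)\big)\ge b-e-o(1).
\end{equation}
Write $\|G\|^2=\limsup_{\varepsilon\to0}\limsup_{T\to\infty}\av{|MG|^2}_j$.

{\it The main terms.} We have $Z_\Phi^*(t,\xi)=Z_{\Phi\widehat\varphi_A(\xi-\cdot)}(t)$. So if $|\Phi|\le1$ and $\Phi$ vanishes near $0$, part (a) gives
$$\Lim\av{|M|^2N_\pm(Z_\Phi)^2}_j=\int(q_\pm*|\widehat\varphi_A|^2)|\Phi|^2\rho=\int q_\pm|\Phi|^2\rho+o_A(1).$$
Here $o_A(1)\to0$ as $A\to\infty$, uniformly in $\Phi$. Both $\Omega$ and $\Psi$ equal $1$ on the support of $q_-$. Hence
\begin{equation}\label{main}
\begin{gathered}
\Lim\av{|M|^2N_-(Z_\Psi)^2}_j=\alpha_-+o_A(1),\\
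\|N_+(Z_\Omega)\|^2\le\alpha_++o_A(1),\qquad\|N_-(Z_\Omega-Z_\Psi)\|=o_A(1).
\end{gathered}
\end{equation}

{\it The frequencies near zero.} We claim that
\begin{equation}\label{centre}
\|N(Z_\Psi-B)\|\ll_A\sqrt\delta,\qquad\limsup_{\varepsilon\to0}\limsup_{T\to\infty}\av{b\,|M|N(Z_\kappa)}_j\ll_A\sqrt\delta .
\end{equation}
In the cuspidal case the first quantity vanishes. Part (a) gives $\|N(Z_\kappa)\|^2\ll\delta$, and the second bound follows by Cauchy's inequality.

In the split case, write $\Omega=\Omega^++\Omega^-$ and $\kappa=\kappa^++\kappa^-$, with $\Omega^\pm$ supported in $\pm\xi\ge\delta$ and $\kappa^\pm\ge0$ supported in $\pm\xi>-\delta/2$. Part (b) applies to each product of a piece of $\Omega$ with a piece of $\Omega$ or of $\kappa$. Uniformly in $x$ and $x'$ we obtain
\begin{equation}\label{mixed}
\big\|Z^{(1)}_\kappa(t+x/\cL)Z^{(2)}_\Omega(t+x'/\cL)\big\|^2+\big\|Z^{(1)}_\Omega(t+x'/\cL)Z^{(2)}_\kappa(t+x/\cL)\big\|^2\ll\delta .
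\end{equation}
For each of the four choices of signs, (b) also gives
$$\big\|(Z^{(1)}_{\Omega^\pm}Z^{(2)}_{\Omega^\pm})_\kappa(t+x/\cL)\big\|^2\le\int_{-1/2}^{1/2}\int_{-1/2}^{1/2}\kappa(\xi_1+\xi_2)^2d\xi_1d\xi_2\ll\delta .$$
Thus all shifts of $H_1$ and of $(H_0)_\kappa$ have seminorm $O(\sqrt\delta)$.

Theorem \ref{t4} does not give the mean square of $H_2$, but we do not need it. The product $H_2(t+x/\cL)H_0(t+x'/\cL)$ is the product of the two functions in (\ref{mixed}). By Cauchy's inequality,
\begin{equation}\label{swap}
\limsup_{\varepsilon\to0}\limsup_{T\to\infty}\big\langle|M|^2|H_2(t+x/\cL)H_0(t+x'/\cL)|\big\rangle_j\ll\delta .
\end{equation}
A function $G$ with spectrum in $(-2,2)$ equals $G_{\Psi_0}$, so
\begin{equation}\label{dom}
N(G)\ll_{A,r}\int|G(t+x/\cL)|(1+|x|)^{-r}dx .
\end{equation}
The spectrum of $H_2$ lies in $|\xi|\le4\delta$. Hence $Z_\Psi-B=(H_1)_\Psi$ up to a negligible error, which gives the first bound in (\ref{centre}). For the second, write $Z_\kappa=(H_0)_\kappa+(H_1)_\kappa+(H_2)_\kappa$ up to a negligible error, and note that $\int|k_\kappa|\ll1$. The first two terms are handled by Cauchy's inequality, and the third by (\ref{swap}) and (\ref{dom}).

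{\it A higher moment.} For fixed $A$, $\delta$ and small $\varepsilon$ we have
\begin{equation}\label{high}
\limsup_{T\to\infty}\av{b^{12/5}}_j\ll_{A,\delta,\varepsilon}1 .
\end{equation}
In the cuspidal case this follows from (\ref{dom}) and (c) with $k=2$, since $\Psi$ is supported in $|\xi|>1/2$. In the split case $\Psi$ is supported in $|\xi|>1/3+2\eta$ for some $\eta>0$. Divide $\Omega$ into a low part supported in $|\xi|<1/6+\eta$ and a high part supported in $|\xi|>1/6$. The product of the two low parts contributes nothing to $B$. In each other product, (c) shows that one mollified factor has a bounded sixth moment and the other a bounded fourth moment. As $\frac14+\frac16=\frac5{12}$, H\"older's inequality gives (\ref{high}).

{\it Conclusion.} Choose $A$ large, then $\delta$ small, then $\varepsilon$ small. By (\ref{gap}), (\ref{main}), (\ref{centre}) and Cauchy's inequality, for large $T$ we have $\av{b^2}_j\ll1$ and
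\begin{equation}\label{gain}
\av{b(b-e)}_j\ge\tfrac12\sqrt{\alpha_-}\big(\sqrt{\alpha_-}-\sqrt{\alpha_+}\big)>0 .
\end{equation}
Every quantity above was estimated in terms of the limits in Theorem \ref{t4}(a)--(c), which do not depend on the $L_j$. So $A$, $\delta$, $\varepsilon$ and the constant in (\ref{high}) are absolute.

Let $\mathcal E$ be the set where $b-e\ge c_1$, with $c_1>0$ small and absolute. Since $e\ge0$, (\ref{gain}) gives $\av{b^2\mathbf 1_{\mathcal E}}_j\gg1$. By (\ref{high}) and H\"older's inequality, $\av{\mathbf 1_{\mathcal E}}_j\gg1$. Together with (\ref{be}) this proves (\ref{E1}).

\sect{Ratios of random Euler products}

Let the $X(p)$ be independent and uniformly distributed on the unit circle, and extend $X$ completely multiplicatively. For $\Real s>1/2$, the series $L_\pi(s,X)=\sum\lambda_\pi(n)X(n)n^{-s}$, the series for its reciprocal, and their Euler products converge in $L^k$ for every finite $k$. For $\Real w=\Real z=1$ put
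$$r_\pi(w,z)=\frac{L_\pi(\frac12+w/\cL,X)}{L_\pi(\frac12+z/(\varepsilon\cL),X)}.$$
Let $\mathbf P(X)$ be obtained from $\mathbf P(t)$ by replacing $p^{-it}$ with $X(p)$.

\begin{lemma}\label{l3}
The moments of $\mathbf P(X)$ converge to those of a centred Gaussian vector $\mathbf g$ with almost surely distinct coordinates. Let $f$ be a monomial in $P$ variables. For fixed $\varepsilon$ the expectation
$$\E\Big(f(\mathbf P(X))\prod_ir_{\pi_i}(w_i,z_i)\prod_l\overline{r_{\pi'_l}(w'_l,z'_l)}\Big)$$
is bounded by a polynomial in the moduli of the variables, uniformly in $T$. As $T\to\infty$ it tends to
$$\E f(\mathbf g)\prod_{\pi_i=\pi'_l}\varepsilon^{-1}\mathcal K_\varepsilon(w_i,z_i,w'_l,z'_l),\qquad\mathcal K_\varepsilon(w,z,w',z')=\frac{(\varepsilon w+\overline{z'})(z+\varepsilon\overline{w'})}{(w+\overline{w'})(z+\overline{z'})}.$$
\end{lemma}

\begin{proof}
By (\ref{RS}) and (\ref{Mert}),
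$$\sum_{p\le Y}\frac{\lambda_j(p)\overline{\lambda_l(p)}}p=n_{jl}\log\log Y+O(1),$$
where $n_{jl}$ is the number of common primitive factors of $L_j$ and $L_l$. The summands of the prime sums are independent and bounded. So the moments of $\mathbf P(X)$ converge to those of the Gaussian vector with covariances $n_{jl}/2$. For $j\ne l$ we have $n_{jj}+n_{ll}-2n_{jl}>0$, so its coordinates are distinct.

Put $\Delta_p=p^{-w/\cL}-p^{-z/(\varepsilon\cL)}$. Let $\Lambda_p=1+\max|\lambda_\pi(p)|$, the maximum being over the $\pi$ that occur. The logarithm of the Euler factor of $r_\pi(w,z)$ at $p$ has mean zero and equals
$$\lambda_\pi(p)X(p)\Delta_p\,p^{-1/2}+O(\Lambda_p^2|\Delta_p|/p).$$
Hence any fixed moment of this factor is $1+O(\Lambda_p^2|\Delta_p|^2/p)$. With $R=|w|+|z|/\varepsilon$ we have $|\Delta_p|\le\min(2p^{-1/\cL},R\log p/\cL)$. So (\ref{Mert}) gives
$$\sum_p\frac{\Lambda_p^2|\Delta_p|^2}p\ll\log(2+R),\qquad\sum_{p\le Y}\frac{\Lambda_p^2|\Delta_p|^2}p\ll\frac{R^2}{\ell^4}.$$
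The first estimate and H\"older's inequality give the polynomial bound. The second shows that the part of $r_\pi(w,z)$ with $p\le Y$ tends to $1$ in every $L^k$.

The parts with $p>Y$ are independent of $\mathbf P(X)$. Since $\sum\Lambda_p^3p^{-3/2}$ converges, the expectation of their product is
$$\exp\Big(\sum_{i,l}\sum_{p>Y}\frac{\lambda_{\pi_i}(p)\overline{\lambda_{\pi'_l}(p)}}p\,\Delta_p(w_i,z_i)\overline{\Delta_p(w'_l,z'_l)}+o(1)\Big).$$
We may restore the primes $p\le Y$ with an error $o(1)$. Multiply out $\Delta_p\overline{\Delta_p}$ and apply (\ref{RS}) to the four resulting sums. The values of $h_{\pi,\pi'}$ cancel in the limit, and the logarithms give the stated product.
\end{proof}

\sect{Evaluation of the diagonal term}

We begin the proof of Theorem \ref{t4}. Let $U(t)$ be one of the functions averaged in (a)--(c), or $U=1$. We shall prove that, for every monomial $f$,
\begin{equation}\label{fact}
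\av{Uf(\mathbf P)}\longrightarrow\mathfrak m(U)\,\E f(\mathbf g)\qquad(T\to\infty),
\end{equation}
where $\mathfrak m(U)$ does not depend on $f$.

This suffices for the conditional means. A Gaussian law is determined by its moments. So if $U\ge0$, the image under $\mathbf P$ of the measure with density $U$ converges weakly to $\mathfrak m(U)$ times the law of $\mathbf g$. The cone defining $S_j$ has boundary of probability zero, and therefore $\av U_j\to\mathfrak m(U)$. The function in (b) is reduced to non-negative ones by polarization.

Split the test functions into parts supported in half-lines and insert (\ref{band}), using its conjugate for the negative half-lines. The errors are negligible, by the convexity bound and H\"older's inequality. The factors $e^{i\theta}$ cancel, except in the cross term between the two half-lines in (a). Apart from that term, we obtain a sum of fractions $(m/n)^{-it}$ with coefficients that vary smoothly with $t/T$. Its {\it diagonal term} is the part with $m=n$. It is found by replacing every $n^{-it}$ with $X(n)$ and taking the expectation. The other terms are shown in \S7 to be negligible.

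The weight in (\ref{band}) is $W(\log n/\cL)$ with $W(y)=\Psi(\theta'(t)/\cL-y)$. It tends to $\Psi(d/2-y)$ with all its derivatives, uniformly in $t$. We separate the variables by Fourier inversion, as in \cite[Appendix D]{GT}:
$$W(y)=\int_{\Real w=1}\widetilde W(w)e^{-wy}|dw|,\qquad V(y)=\int_{\Real z=1}\widetilde V(z)e^{-zy}|dz| .$$
Both transforms decay rapidly. The random counterpart of $e^{-i\theta_\pi}M_\pi Z_{\pi,\Psi}$ is then
\begin{equation}\label{rep}
\sqrt\varepsilon\iint\widetilde W(w)\widetilde V(z)\,r_\pi(w,z)\,|dw||dz| .
\end{equation}
In the split case, that of $e^{-i\theta}MZ_\Psi$ is
$$\varepsilon\iiint\widetilde W(w)\widetilde V(z_1)\widetilde V(z_2)\,r_{\pi_1}(w,z_1)r_{\pi_2}(w,z_2)\,|dw||dz_1||dz_2| .$$
By Lemma \ref{l3} and dominated convergence, the diagonal term has a limit of the form (\ref{fact}). Here $\mathfrak m(U)$ is an integral of kernels $\mathcal K_\varepsilon$ against the transforms, so it does not depend on the $L_j$. The bounds in terms of $C^r$-norms follow from the same representation. This deals with (c).

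In (a) and (b) each primitive factor contributes exactly one kernel $\mathcal K_\varepsilon$, and the powers of $\varepsilon$ cancel. The kernel is polynomially bounded, uniformly in $\varepsilon\le1$, and
$$\lim_{\varepsilon\to0}\mathcal K_\varepsilon=\frac1{w+\overline{w'}}\cdot\frac{z\overline{z'}}{z+\overline{z'}}.$$
Integration of the second factor against $\widetilde V(z)\overline{\widetilde V(z')}$ gives $\int_0^\infty V'^2=1$. Also, for $\nu=1,2$,
$$\iint\frac{\widetilde W_1(w)\overline{\widetilde W_2(w')}}{(w+\overline{w'})^\nu}|dw||dw'|=\int_0^\infty W_1(y)\overline{W_2(y)}\,y^{\nu-1}dy .$$
Put $y=d/2-\xi$. With $\nu=1$ we get the limits stated in (b) and in the cuspidal case of (a). With $\nu=2$ we get the limit in the split case of (a).

It remains to consider (d). In the random model,
$$\|E_\pi^\pm-e^{\pm\cP_\pi}\|_{L^4}\le2^{-\ell^{3/2}}\|e^{2|\cP_\pi|}\|_{L^4}\ll2^{-\ell^{3/2}}\cL^C,$$
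while the other factor has $L^4$-norm $O(\cL^C)$. So we may replace $E_\pi^\pm$ with $e^{\pm\cP_\pi}$. After separating the variables we need the mean square of $e^{-\cP_\pi}L_\pi(\frac12+w/\cL,X)$. Its Euler factor at $p$ is
$$1+O\big(\Lambda_p^2|p^{-w/\cL}-1|^2p^{-1}+\Lambda_p^4p^{-2}\big)\quad(p\le Y),\qquad1+O\big(\Lambda_p^2p^{-1-2/\cL}\big)\quad(p>Y).$$
By (\ref{Mert}) the product is $O((\ell|w|)^C)$. The same argument applies to the reciprocal, with $z/\varepsilon$ in place of $w$. Hence the diagonal terms in (d) are $O(\ell^C)$.

\sect{Estimation of the non-diagonal part}

Integration by parts shows that a term containing $(m/n)^{-it}$ is smaller than any power of $T$ when $|\log(m/n)|\gg T^{\eta-1}$ for a fixed $\eta>0$. The factors $f(\mathbf P)$ and $|E^\pm_\pi|^2$ enlarge $m$ and $n$ by $T^{o(1)}$, and each factor $|M_\pi|^2$ enlarges them by at most $T^\varepsilon$. If $\Psi$ is supported in $\pm\xi>u$, the sum (\ref{band}) has length $O(T^{d/2-u})$. The conditions on the supports therefore ensure that $m,n\le T^{1-\eta}$, for small $\varepsilon$ and some $\eta>0$, in the following cases:
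\begin{itemize}
\item in (a), when $0$ is not in the support;
\item in (b), in (c), and for $U=1$;
\item in the second mean of (d), and in the first if $d_\pi=1$.
\end{itemize}
In all these cases the non-diagonal part is negligible.

The cross term in (a) consists of terms $e^{\pm2i\theta(t)}(m/n)^{\mp it}$ with $m\le T^{2-\eta}$. The derivative of the phase is $\gg\cL$ in modulus, so these terms are also negligible.

We are left with the mean squares in (a) and (d) for a cusp form, where $\Psi$ is supported in $\xi>-\eta$ and now $\eta=1/100$. We use the following special case of a theorem of Harcos \cite[Theorem 1]{Har}.

\begin{lemma}\label{l4}
Let $\lambda(n)$ be the normalized coefficients of a fixed holomorphic or Maass cusp form of any level and character. Let $g(x,y)$ be smooth and supported in $x,y\asymp\mathcal X$, with $\partial_x^i\partial_y^kg\ll_{i,k}(R/\mathcal X)^{i+k}$ and $R\ge1$. Then, for coprime positive integers $l_1,l_2$ and $h\neq0$,
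$$\sum_{l_1m-l_2n=h}\lambda(m)\overline{\lambda(n)}\,g(l_1m,l_2n)\ll R^{11/10}\mathcal X^{9/10+o(1)}.$$
\end{lemma}

For small $\varepsilon$, the weight $|M|^2f(\mathbf P)$ or $|E_\pi^-|^2$ is a combination of fractions $(l_1/l_2)^{-it}$ with coprime $l_1,l_2\le T^\eta$. The sum of the moduli of its coefficients is $O(T^\eta)$. Fix one fraction, and localize smoothly to $l_1m\asymp\mathcal X$, where $\mathcal X\ll T^{1+2\eta}$. Only the shifts $h=l_1m-l_2n$ with $0<|h|\le\mathcal XT^{\eta-1}$ matter. For such an $h$, put $x=l_1m$ and $y=l_2n$. The coefficient of $\lambda(m)\overline{\lambda(n)}$ is the cut-off times
$$\sqrt{\frac{l_1l_2}{xy}}\int\omega(\tau)\Big(1-\frac hx\Big)^{iT\tau}\Psi\Big(\frac{\theta'(T\tau)-\log(x/l_1)}\cL\Big)\overline\Psi\Big(\frac{\theta'(T\tau)-\log(y/l_2)}\cL\Big)d\tau .$$
After inserting a redundant cut-off in $y$, this is $\sqrt{l_1l_2}/\mathcal X$ times a function allowed in Lemma \ref{l4} with $R=T^\eta$. Summing over $h$, $\mathcal X$ and the fractions, we obtain
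$$\ll T^\eta\cdot T^{\eta-1}\cdot T^\eta\cdot T^{11\eta/10}\cdot T^{(1+2\eta)9/10+o(1)}\ll T^{-1/30}.$$
All these estimates involve only finitely many derivatives of the test functions. This proves (\ref{fact}) and Theorem \ref{t4}, and with them Theorems \ref{t1} and \ref{t2}.

\sect{Forms with real coefficients}

Multiply $Q$ by a constant and identify $\mathbb Z^2$ with a plane lattice of covolume one, so that $Q(v)=|v|^2$. Then $\theta'(t)=\log(t/\pi)+o(1)$. Call $T$ {\it regular} if there is no integral form with coefficients at most $\cL^{300}$ in modulus, some real multiple of which differs from $Q$ by at most $\cL^{300}/T$ in each coefficient.

The next lemma takes the place of Lemma \ref{l4}. Close values of binary forms were studied in \cite{EMM}. Matching rational points by a projective map is a device used by Huxley \cite{Hu}.

\begin{lemma}\label{l5}
Let $T$ be large and regular. There is a linear map $\iota$, either the identity or a rational reflection with denominator $\cL^{O(1)}$, such that $Q(\iota v)=Q(v)(1+O(\cL^{12}/T))$ and
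$$\sum\frac1{|v||v'|}\ll_Q\sqrt\cL .$$
The sum is over $0<|v|,|v'|\le2\sqrt T$ with $|\log(Q(v)/Q(v'))|\le\sqrt\cL/T$ and $v'\ne\pm v,\pm\iota v$.
\end{lemma}

\begin{proof}
Put $K=\cL^3$. Let $R$ run over powers of two, and consider the pairs with $R/2<\max(|v|,|v'|)\le R$. Each has weight $O(R^{-2})$. Write $v-v'=k\ba$ and $v+v'=k'\ba'$, with $\ba,\ba'$ primitive and $k,k'\ge1$. By symmetry we may assume $k\ge k'$. Put $U=2R/k$ and $U'=2R/k'$. Since $Q(v)-Q(v')=kk'\,\ba\cdot\ba'$, we have
$$|\ba|\le U,\qquad|\ba'|\le U',\qquad|\ba\cdot\ba'|\ll\sqrt\cL\,UU'/T .$$

A symmetric convex set of area $\mathcal A$ contains $O(1+\mathcal A)$ primitive vectors. Fix $k,k'$ and one of $\ba,\ba'$, and apply this to the other. In any family of pairs $(\ba,\ba')$, the number of pairs is then at most a constant times the number of $\ba$ that occur, plus $O(\sqrt\cL\,U^2U'^2/T)$. The same holds with $\ba'$ in place of $\ba$. The second term contributes $O(\sqrt\cL)$ after summation over $k,k',R$, so only the first needs attention.

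We discard three families.
\begin{itemize}
\item If $U>\sqrt T K^{-20}$, then $k\ll K^{20}$ and there are $O(\ell)$ values of $R$. As there are $O(U^2)$ vectors $\ba$, the contribution is $O(\ell^2)$.
\item The terms with $k'\le k/K$ contribute $O(\cL^2/K)$.
\item The terms with $\min(|\ba|,|\ba'|)\le U/K$ contribute $O(\cL^2/K^2)$.
\end{itemize}
In the remaining pairs $U/K\le|\ba|,|\ba'|\le UK$, and the angle between $\ba$ and $\ba'$ is within $\beta=K^4/T$ of a right angle.

Suppose that $U\le K^{20}$. Then $\ba\cdot\ba'$ is a linear form in the three coefficients of $Q$. Its coefficients are half-integers of size $O(K^{42})$, and its value is $O(K^{46}/T)$. Two different unordered pairs of lines $\{\mathbb R\ba,\mathbb R\ba'\}$ give independent linear forms. Then $Q$ would be within $O(K^{88}/T)$ of a multiple of their vector product, contrary to regularity. So at most one pair of lines occurs, for all $k,k',R$ together. If there is one, define $\iota\ba=-\ba$ and $\iota\ba'=\ba'$; otherwise let $\iota$ be the identity. The pairs in question have $v'=\pm\iota v$ and are excluded from the sum.

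Finally let $K^{20}<U\le\sqrt TK^{-20}$, so that $\beta U^2\le K^{-36}$. We show that at most $U^2/K$ lines $\mathbb R\ba$ occur for given $k,k'$. These terms then contribute $O(\cL^2/K)$, and the lemma follows.

Suppose that more lines occur, and mark their directions on the circle $\mathbb R/\pi\mathbb Z$. Marked points are at least $U^{-2}$ apart. Repeated bisection gives arcs $I_0\subset I_1\subset\dots\subset I_n$, ending with the whole circle, such that $|I_{i+1}|=2|I_i|$, $|I_0|\asymp K^2/U^2$, and $I_i$ contains $\gg|I_i|U^2/K$ marked points. In particular, $I_i$ contains three marked points at mutual distances $\gg|I_i|/K$.

Take three such vectors $\ba_1,\ba_2,\ba_3$ for $I_0$, with partners $\ba'_1,\ba'_2,\ba'_3$. Put $d_1=\det(\ba_2,\ba_3)$, and define $d_2,d_3$ cyclically and $d'_i$ likewise. These are non-zero integers with $d_i\ll K^2$ and $d'_i\ll K^4$, and $\sum d_i\ba_i=\sum d'_i\ba'_i=0$. Let $\gamma$ be $d_1d_2d_3$ times the linear map $d_i\ba_i\mapsto d'_i\ba'_i$. It is integral, and $0<|\det\gamma|\ll K^{18}$. Write $\gamma=|\det\gamma|^{1/2}J\sigma$, where $J$ is the rotation by a right angle.

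Suppose that $\gamma$ takes three marked lines in $I_i$, at mutual distances $\gg|I_i|/K$, to their partners. This holds for $i=0$. Let $e_1,e_2,e_3$ be unit vectors on these lines. The map $\sigma$ preserves area and turns each of the lines by at most $\beta$. Hence $|\sigma e_1||\sigma e_2|=1+o(1)$, and similarly for the other pairs, so each $|\sigma e_m|$ is $1+o(1)$. For unit vectors $e$ with direction in $I_{i+1}$, linearity and Lagrange interpolation of the quadratic form $\det(e,\sigma e)$ now give
\begin{equation}\label{interp}
|\sigma e|\ll K,\qquad\det(e,\sigma e)\ll K^2\beta .
\end{equation}
So for every marked $\ba$ in $I_{i+1}$, with partner $\ba'$,
$$|\det(\gamma\ba,\ba')|\ll K^9\cdot U^2K\cdot K^2\beta\le K^{-24}.$$
This integer must vanish. Thus $\gamma$ takes every marked line in $I_{i+1}$ to its partner.

By induction (\ref{interp}) holds on the whole circle, and so $\sigma=\pm1+O(K^2\beta)$. The integral form $\det(v,\gamma v)$ then equals $\pm|\det\gamma|^{1/2}Q(v)(1+O(K^2\beta))$. This contradicts regularity.
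\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By Theorem \ref{t1} we may assume that $Q$ is not proportional to an integral form. Then arbitrarily large $T$ are regular. Otherwise the integral forms attached to $2^n$ and $2^{n+1}$ would be proportional for all large $n$, and $Q$ would be a multiple of them. All large $T$ are regular for almost all $Q$, by the Borel--Cantelli lemma. The same is true for algebraic $Q$, by Liouville's inequality. Let $T$ be large and regular, and let $Z$ be the Hardy function of $\zeta_Q$.

{\it The mean square.} We claim that there is a number $\rho_T$, lying between two positive absolute constants, such that
\begin{equation}\label{flat}
\av{|Z_\Phi|^2}=\rho_T\cL\int_{-1}^1|\Phi|^2+o(\cL)
\end{equation}
if $\Phi$ vanishes near $0$. For any $\Phi$, we claim that $\av{|Z_\Phi|^2}\ll\cL\int|\Phi|^2+o(\cL)$ with an absolute constant. The errors are controlled by a $C^r$-norm of $\Phi$.

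Choose a smooth $W$ with $W(y)+W(-y)=1$ and $W(y)=0$ for $y\le-1$. Split $\Phi(\xi)$ into $\Phi(\xi)W(\pm\cL\xi)$. This costs only a power of $\cL$ in the error of (\ref{band}), and each of the two sums is restricted to $|v|\le2\sqrt T$. If $\Phi$ vanishes near $0$, their cross term is negligible as in \S7. In general we use the triangle inequality.

Expand the square of one sum. The pairs $v'=\pm v$ give $2\pi\cL$ times the integral of $|\Phi|^2$ over the corresponding half of $[-1,1]$, with error $o(\cL)$.

Suppose that $\iota$ is a reflection. In the pairs $v'=\pm\iota v$, the vector $v$ runs over a sublattice of index $\cL^{O(1)}$. These pairs carry the factor $\av{(Q(\iota v)/Q(v))^{it}}$, which depends only on the direction of $v$ and has derivative $\cL^{O(1)}$. We replace the sum by an integral; the vectors with $|v|\le\cL^{O(1)}$ cost $O(\ell)$. The result is $b_T$ times the previous main term, with $b_T$ independent of $\Phi$. Since $\omega$ is a probability density, $\inf_x\int\omega(\tau)\cos(x\tau)d\tau>-1$. So $1\ll1+b_T\le2$.

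The pairs in Lemma \ref{l5} contribute $O(\sqrt\cL)$. For all other pairs, divide the values of $\log Q(v)$ into intervals of length $1/T$, and let $m_i$ be the sum of $|v|^{-1}$ over the $i$th interval. By Lemma \ref{l5}, $\sum m_i^2\ll\cL$. Integration by parts bounds the contribution of these pairs by a multiple of
$$\sum_{|i-i'|\ge\sqrt\cL-1}\frac{m_im_{i'}}{|i-i'|^{10}}=o(1).$$
This proves both claims.

{\it The criterion.} Take $a=3/8$, and replace $q_-$ by its restriction to $|\xi|\ge0.84$. This only decreases $N_-$, so (\ref{crit}) remains true. The inequality (\ref{gap}) holds for a constant density on $[-1,1]$, since
$$\int_0^{3/8}q=\frac{88}{15}\Big(\frac38\Big)^5<0.0436,\qquad-\int_{0.84}^1q>0.0460 .$$
Take an even $\Psi$ with values in $[0,1]$, equal to $1$ for $0.84\le|\xi|\le9/8$ and supported in $0.839<|\xi|<2$. Repeat the cuspidal case of \S4 with $M=\cL^{-1/2}$, $B=Z_\Psi$ and the average $\av\cdot$. The two claims above replace Theorem \ref{t4}(a). We arrive at (\ref{gain}), which did not use (\ref{high}). Hence
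\begin{equation}\label{last}
\av{b^2\mathbf 1_{\mathcal E}}\gg1
\end{equation}
with an absolute constant, and every point of $\mathcal E$ is within $A/\cL$ of a simple zero of $Z$.

Only vectors with $|v|\le\mathcal V=T^{0.081}$ occur in $B$, so $b\ll\mathcal V$. By (\ref{last}) the measure of $\mathcal E$ is $\gg T^{-0.162}$. This proves (b).

{\it The fourth moment.} Part (a) follows from (\ref{last}) by Cauchy's inequality once $\av{b^4}\ll1$ with an absolute constant. By (\ref{band}), (\ref{dom}) and integration by parts, it suffices to show that
\begin{equation}\label{fourth}
\sum_{0<|v_i|\le\mathcal V}\frac1{|v_1||v_2||v_3||v_4|}\Big(1+T\Big|\log\frac{Q(v_1)Q(v_2)}{Q(v_3)Q(v_4)}\Big|\Big)^{-100}\ll\cL^2
\end{equation}
for $T\ge T_0(Q)$, again with an absolute constant. Regard
$$\Delta=Q(v_1)Q(v_2)-Q(v_3)Q(v_4)$$
as a polynomial in the three coefficients of the original form, or in $\alpha$ when the form is $m^2+\alpha n^2$. It has degree at most two and integer coefficients of size $O(\mathcal V^4)$. The logarithm in (\ref{fourth}) is $\gg|\Delta|\mathcal V^{-4}$ in modulus.

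Suppose that $\Delta$ vanishes identically, and write $v_i=k_i\ba_i$ with $\ba_i$ primitive. By unique factorization, $(\ba_3,\ba_4)$ agrees with $(\ba_1,\ba_2)$ up to order and the signs of the coordinates, and $k_1k_2=k_3k_4$. These terms contribute
$$\ll\Big(\sum_{0<|v|\le\mathcal V}|v|^{-2}\Big)^2\sum_n\frac{\tau(n)^2}{n^2}\ll\cL^2,$$
where $\tau(n)$ is the divisor function. The constant is absolute for $T\ge T_0(Q)$.

If $\Delta$ does not vanish identically, then in a compact set of forms those with $|\Delta|\le\eta$ have measure $O(\sqrt\eta)$. So the integral of the remaining terms of (\ref{fourth}) over this set is
$$\ll\mathcal V^4(\mathcal V^4/T)^{1/2}=T^{-0.014}.$$
For $2^n\le T\le2^{n+1}$ these terms are majorized by the same sum with $T=2^n$ and $\mathcal V=2^{0.081(n+1)}$. By the Borel--Cantelli lemma, their total is $o(1)$ for almost all $Q$.

For $m^2+\alpha n^2$, the numbers $1,\alpha,\alpha^2$ are algebraic and linearly independent over $\mathbb Q$. By Schmidt's theorem \cite{Sch}, a non-zero integral combination of them with coefficients at most $H$ is $\gg_\eta H^{-2-\eta}$ in modulus, for every $\eta>0$. So the logarithm in (\ref{fourth}) is at least $\mathcal V^{-12-o(1)}\ge T^{-0.98}$ in modulus, and the remaining terms are negligible. This proves (a).
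\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} L. Alp\"oge, R. Furman, More than two thirds of the zeta zeros are simple and on the critical line, arXiv:2608.13637.
\bibitem{BH} E. Bombieri, D. A. Hejhal, On the distribution of zeros of linear combinations of Euler products, Duke Math. J. 80 (1995).
\bibitem{Bo} A. R. Booker, Simple zeros of degree 2 $L$-functions, J. Eur. Math. Soc. 18 (2016).
\bibitem{CGG} J. B. Conrey, A. Ghosh, S. M. Gonek, Simple zeros of the zeta function of a quadratic number field. I, Invent. Math. 86 (1986).
\bibitem{DH} H. Davenport, H. Heilbronn, On the zeros of certain Dirichlet series, J. London Math. Soc. 11 (1936).
\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, Ann. of Math. 161 (2005).
\bibitem{dF} A. de Faveri, Simple zeros of GL(2) $L$-functions, J. Eur. Math. Soc. 27 (2025).
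\bibitem{GT} B. Green, T. Tao, Linear equations in primes, Ann. of Math. 171 (2010).
\bibitem{Haf} J. L. Hafner, Zeros on the critical line for Dirichlet series attached to certain cusp forms, Math. Ann. 264 (1983).
\bibitem{Hall} R. R. Hall, The behaviour of the Riemann zeta-function on the critical line, Mathematika 46 (1999).
\bibitem{Har} G. Harcos, An additive problem in the Fourier coefficients of cusp forms, Math. Ann. 326 (2003); arXiv:math/0101096.
\bibitem{HB} D. R. Heath-Brown, Simple zeros of the Riemann zeta-function on the critical line, Bull. London Math. Soc. 11 (1979).
\bibitem{Hu} M. N. Huxley, The rational points close to a curve II, Acta Arith. 93 (2000).
\bibitem{IK} H. Iwaniec, E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
\bibitem{Kim} H. Kim, P. Sarnak, Appendix 2 to H. Kim, Functoriality for the exterior square of ${\rm GL}_4$ and the symmetric fourth of ${\rm GL}_2$, J. Amer. Math. Soc. 16 (2003).
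\bibitem{La} Y. Lamzouri, Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions, arXiv:2610.26841.
\bibitem{LV} P.-L. Lions, C. Villani, R\'egularit\'e optimale de racines carr\'ees, C. R. Acad. Sci. Paris 321 (1995).
\bibitem{Mi} T. Miyake, Modular Forms, Springer, 1989.
\bibitem{RS} M. Radziwi\l\l, K. Soundararajan, Selberg's central limit theorem for $\log|\zeta(1/2+it)|$, Enseign. Math. 63 (2017).
\bibitem{R16} I. S. Rezvyakova, On the zeros of linear combinations of $L$-functions of degree two on the critical line. Selberg's approach, Izv. Math. 80 (2016).
\bibitem{R24} I. S. Rezvyakova, The Epstein zeta-function contains a positive proportion of non-trivial zeros on the critical line, arXiv:2411.18492.
\bibitem{Sch} W. M. Schmidt, Simultaneous approximation to algebraic numbers by rationals, Acta Math. 125 (1970).
\bibitem{S42} A. Selberg, On the zeros of Riemann's zeta-function, Skr. Norske Vid. Akad. Oslo I, no. 10 (1942).
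\end{thebibliography}

\end{document}
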